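\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}

\title{Dehn twists to any power at least $44$, and windmills of strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $N\geq 44$ and every orientable surface of finite type, the $N$-th powers of Dehn twists satisfy no relations other than the conjugation relations. This was known for the multiples of an unspecified integer depending on the surface. It fails for $N\leq 5$ in positive genus. We also compute the homology of the group generated by these powers, and deduce that the Deligne--Mumford compactification, ramified to order $N\geq 44$ along its boundary, is aspherical. The method is a windmill construction in which annular projections are replaced by graphs of strands.
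\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a connected oriented surface of finite type, without boundary and of negative Euler characteristic, and let $\MCG(\Sigma)$ be its mapping class group. Write $T_c$ for the Dehn twist about a curve $c$. The $N$-th powers of Dehn twists always satisfy
$$T_a^N\,T_c^N\,T_a^{-N}=T^N_{T_a^N(c)} .$$
Ivanov asked whether these relations present the group $\Gamma_N$ that they generate, for all sufficiently large $N$ \cite[\S 12]{I}. Funar conjectured that they do on closed surfaces as soon as $N\geq 4$ and the genus is at least $2$, or $N\geq 3$ and the genus is at least $4$ \cite{Fu}.

The closest earlier result is due to Dahmani \cite{D}. For closed $\Sigma$, it provides an integer $N_0(\Sigma)$ such that, if $N$ is a \emph{multiple} of $N_0(\Sigma)$, then $\Gamma_N$ and the normal closure of each $T_c^N$ have presentations whose relators are commutators of twists about disjoint curves. This integer is not explicit. It depends on a finite colouring of the curves, and on the subgroup preserving the colours, constructed in \cite{BBF}. Later work on the quotient groups \cite{DHS,BHMS,MS} keeps a hypothesis of this form. For a finite collection of curves, large powers generate a right-angled Artin group \cite{K}, and there are explicit bounds depending on the collection \cite{Seo}.

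We remove the divisibility condition and the dependence on the surface. We also let the exponent vary with the curve. A \emph{system of exponents} is a function $n$ from the set of curves to $\{0\}\cup\{44,45,46,\dots\}$ that is invariant under all the mapping classes $T_a^{n(a)}$. Define
$$G(\Sigma,n)=\Big\langle\, t_c \ \Big|\ t_c=1 \text{ if } n(c)=0,\quad t_a\,t_c\,t_a^{-1}=t_{T_a^{n(a)}(c)} \,\Big\rangle ,$$
where $a$ and $c$ range over all curves.

\begin{theo}\label{theo;main}
For every $\Sigma$ and every system of exponents $n$, the homomorphism $G(\Sigma,n)\to\MCG(\Sigma)$ sending $t_c$ to $T_c^{n(c)}$ is injective. Moreover, this group has a presentation whose generators are some of the $t_c$, and whose relators are commutators $[t_c,wt_{c'}w^{-1}]$ with $w(c')$ disjoint from $c$.

In particular, this applies to $\Gamma_N$, and to the normal closure of $T_c^N$ for any curve $c$, for every $N\geq 44$.
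\end{theo}

Surfaces with boundary are covered as well: glue a twice-punctured disc to each boundary component, and give the new curves exponent $0$. On the other hand, some lower bound on $N$ is needed, and the range conjectured by Funar is too large.

\begin{theo}\label{theo;small}
If $\Sigma$ has positive genus and $1\leq N\leq 5$, the conjugation relations do not present $\Gamma_N$.
\end{theo}

Thus the best bound valid for all surfaces lies between $6$ and $44$. We expect it to be $6$, the value at which the triangle group $(2,3,N)$ becomes infinite. We do not prove this, and the range $6\leq N\leq 43$ is left open.

The proof of Theorem \ref{theo;main} also gives information in all degrees. Let $\overline{\mathcal M}_{g,p}[N]$ be the Deligne--Mumford stack of stable curves, ramified to order $N$ along each branch of the boundary. It was studied by Eyssidieux and Funar \cite{EF}, who showed that it is uniformizable for odd $N\geq5$, outside two exceptional cases.

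\begin{theo}\label{theo;homology}
\begin{enumerate}
\item For every system of exponents, $H_k(G(\Sigma,n);\bbZ)$ is free abelian. A basis is given by the fundamental classes of the subgroups $\langle t_c,\, c\in\sigma\rangle\simeq\bbZ^k$, one for each $G(\Sigma,n)$-orbit of multicurves $\sigma$ having $k$ components, all of nonzero exponent.
\item For $N\geq44$ and $2g-2+p>0$, the universal cover of $\overline{\mathcal M}_{g,p}[N]$ is a contractible manifold. In particular, the quotient of the pure mapping class group by $\Gamma_N$ has the rational cohomology of $\overline{\mathcal M}_{g,p}$.
\end{enumerate}
\end{theo}

We now describe the argument, and what it borrows.

We enlarge a convex set of curves step by step, and control the group generated by the twists about its members. This is the windmill method of \cite{DGO}, developed in \cite{D} and \cite{CMM}. The two ways of enlarging the set, by \emph{gaps} and by \emph{neighbours}, come from \cite{D}. We use no colouring, however. All gaps are added at once, and a ping-pong argument in the style of \cite{K,CLM} shows that they generate a right-angled Artin group.

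Annular projections cannot be kept bounded in such a process. If $a$ and $b$ meet once and $c$ bounds their regular neighbourhood, then $(T_a^NT_b^N)^k$ twists about $k/2$ times around $c$, although $a$ and $b$ are disjoint from $c$. The convexity arguments of \cite{D} discard twists disjoint from $c$ when estimating at $c$, and we do not see how to do so in the presence of this example. No result of \cite{D} is used below.

We project instead to a graph of \emph{strands} crossing $c$, which records the twisting together with the arcs on both sides of $c$. These graphs satisfy a Behrstock inequality \cite{Beh} with a small constant. Its proof adapts an argument of Leininger, recorded in \cite{Man}.

One must then show that twists disjoint from $c$ cannot cancel the effect of $t_c$ on strands. This is a statement about short loops of arcs in $\Sigma\setminus c$, which we simplify by bending them, as in the lifting procedure of \cite{DHS}. A windmill shows that a loop that cannot be simplified has a long corner. Using only this corner would lose a constant at each step of the induction on the surface. We find a second corner with a second windmill, centred at the first corner. Two corners together pay for the loss, and this is what makes the bound uniform.

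\section{Projections to strands}

\subsection{Conventions, and framed arcs}

We give $\Sigma$ a complete hyperbolic metric of finite area. \emph{Curves} are simple closed geodesics, and \emph{arcs} are simple geodesics joining punctures. Two of them \emph{cross} if their intersection number $i(\cdot,\cdot)$ is positive, and are \emph{disjoint} otherwise. In particular a curve is disjoint from itself.

The complexity of a surface of genus $g$ with $p$ punctures is $3g-3+p$. For a curve $c$, we regard the components of $\Sigma\setminus c$ as punctured surfaces. They have smaller complexity, and their curves are the curves $e\neq c$ of $\Sigma$ disjoint from $c$. A system of exponents restricts to them.

Write $G=G(\Sigma,n)$. It acts on curves and arcs through $\MCG(\Sigma)$. Let $G^c$ be the subgroup generated by the $t_e$ with $e\neq c$ disjoint from $c$. It commutes with $t_c$, and $gG^cg^{-1}=G^{gc}$ for $g\in G$.

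Let $p$ be a puncture, $\tilde p\in\partial\bbH^2$ a lift of it, and $\gamma$ a generator of the stabilizer of $\tilde p$ in $\pi_1(\Sigma)$. A \emph{framed arc} at $p$ is a lift of an arc that issues from $\tilde p$. Framed arcs are linearly ordered by their other endpoints, in such a way that $\gamma\alpha>\alpha$. Set
$$\lfloor\alpha,\beta\rfloor=\max\{k:\gamma^k\alpha\leq\beta\},\qquad \lceil\alpha,\beta\rceil=\min\{k:\gamma^k\alpha\geq\beta\}.$$
The intersection number of two framed arcs is that of the underlying arcs.

A Dehn twist has a unique lift that is the identity on a horoball at $\tilde p$. These lifts satisfy the conjugation relations, so $G$ acts on framed arcs. The action preserves the order and commutes with $\gamma$, and $t_e$ fixes every framed arc disjoint from $e$.

\subsection{The graph of strands}

Let $c$ be a curve, $\tilde c$ a lift, and $\gamma$ a generator of its stabilizer. Let $\Omega^-$ and $\Omega^+$ be the components of the complement of the preimage of $c$ that are adjacent to $\tilde c$, on the left and on the right.

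An \emph{end} of $\Omega^\pm$ is either one of its cusps, or one of its boundary lines other than $\tilde c$. We represent an end by a closed subset of $\partial\bbH^2$: the cusp itself, or the interval that the line cuts off from $\Omega^\pm$. These subsets are pairwise disjoint, so the ends on each side are linearly ordered in the direction of $\gamma$.

The region $\Omega^\pm$ is the universal cover of a component $\Sigma^\pm$ of $\Sigma\setminus c$, and $\tilde c$ corresponds to a puncture $c^\pm$ of $\Sigma^\pm$. We identify the framed arcs of $\Sigma^\pm$ at $c^\pm$ with the ends that they reach.

\begin{defi}[Strands]
A \emph{$c$-strand} is a pair $(I,J)$ of framed arcs, at $c^-$ and at $c^+$ respectively, modulo the diagonal action of $\gamma$. For $\xi=(I,J)$ and $\xi'=(I',J')$, let $\tau(\xi,\xi')$ be the number of integers $k$ such that
$$(\gamma^kI<I' \text{ and }\gamma^kJ>J')\quad\text{or}\quad(\gamma^kI>I'\text{ and }\gamma^kJ<J'),$$
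and set
$$\kappa(\xi,\xi')=1+\tau(\xi,\xi')+\max\{i(I,I'),\,i(J,J')\}.$$
The graph $\calA_c$ has the $c$-strands as vertices, and an edge of length $\kappa(\xi,\xi')$ between $\xi$ and $\xi'$ whenever $\kappa(\xi,\xi')\leq3$. Its path metric, with values in $[0,\infty]$, is $d_c$.
\end{defi}

A mapping class $f$ induces an isometry $\calA_c\to\calA_{fc}$. The twist $T_c$ acts by $(I,J)\mapsto(I,\gamma^{\pm1}J)$. An element $h\in G^c$, given as a word, acts by $(I,J)\mapsto(h^-I,h^+J)$, where $h^\pm\in G(\Sigma^\pm,n)$ is obtained by keeping the letters that lie in $\Sigma^\pm$.

Let $x$ be a curve or an arc crossing $c$. A lift of $x$ crossing $\tilde c$ has its endpoints in one end on each side, so it defines a $c$-strand. Let $\pi_c(x)$ be the set of these strands. For a set $X$ of curves, $\pi_c(X)$ is the union of the $\pi_c(x)$ over those $x\in X$ that cross $c$. For $x,y$ crossing $c$, put
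$$\delta_c(x,y)=\max\{d_c(\xi,\eta):\xi\in\pi_c(x),\ \eta\in\pi_c(y)\}.$$
This satisfies the triangle inequality.

A geodesic line \emph{cuts} the strand $(I,J)$ if its endpoints avoid $I\cup J$ and separate $I$ from $J$. A strand \emph{misses} $y$ if no lift of $y$ cuts it.

\subsection{Three estimates}

\begin{lemma}[Counting]\label{lem;count}
Let $\xi$ be a $c$-strand, and let $y$ cross $c$. Among the lifts of $y$ that cut $\xi$, suppose that $l$ lie on the left of $\tilde c$, that $m$ cross $\tilde c$, and that $r$ lie on its right. Then $\kappa(\xi,\eta)\leq1+m+\max\{l,r\}$ for all $\eta\in\pi_c(y)$. In particular:
\begin{enumerate}
\item if $\xi$ misses $y$, it is within $1$ of every $c$-strand of $y$;
\item if $x$ and $y$ cross $c$ and are disjoint, then $\delta_c(x,y)\leq1$;
\item if $x$ and $y$ are arcs crossing $c$ and $i(x,y)\leq2$, then $\delta_c(x,y)\leq1+i(x,y)$.
\end{enumerate}
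\end{lemma}

\begin{proof}
Write $\xi=(I,J)$ and $\eta=(I',J')$. Each integer counted by $\tau(\xi,\eta)$ gives a translate of $\eta$ whose ends alternate with those of $\xi$. The lift of $y$ carrying this translate cuts $\xi$ and crosses $\tilde c$. These lifts are distinct, so $\tau(\xi,\eta)\leq m$.

The number $i(I,I')$ counts the lifts to $\Omega^-$ of the arc $I'$ whose two ends alternate with $\tilde c$ and $I$. Each of them is the intersection of $\Omega^-$ with a lift of $y$, which cuts $\xi$ and lies on the left of $\tilde c$. Hence $i(I,I')\leq l$, and likewise $i(J,J')\leq r$.

For the last two points, a line that cuts a strand of $x$ crosses the lift of $x$ defining that strand. If $x$ is an arc, exactly $i(x,y)$ lifts of $y$ cross this lift.
\end{proof}

\begin{lemma}[Behrstock inequality]\label{lem;behr}
Let $b$ be a curve and $y$ a curve or an arc, both crossing $c$. If $\delta_c(b,y)\geq4$, then $y$ crosses $b$ and has a $b$-strand that misses $c$. This strand is within $1$ of every $b$-strand of $c$, and $\delta_b(y,c)\leq2$.
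\end{lemma}

\begin{proof}
Take $\eta=(I,J)\in\pi_c(y)$ at distance at least $4$ from a strand of $b$, and let $\tilde y$ be the lift defining it. Count the lifts of $b$ cutting $\eta$ as in Lemma \ref{lem;count}. Then $m+\max\{l,r\}\geq3$, say $m+l\geq3$.

These lifts are pairwise disjoint, and consecutive among the lifts of $b$ crossing $\tilde y$. From $I$ to $J$, we meet first those on the left of $\tilde c$, then those crossing it, then those on its right. The first three, $b_1,b_2,b_3$, define a $b$-strand $\zeta$ of $y$. Its ends are the interval cut off by $b_1$, which contains $I$, and the interval cut off by $b_3$, which contains $J$.

Since $b_3$ is not on the right of $\tilde c$, the second interval contains an endpoint of $\tilde c$. Every other lift of $c$ crossing $\tilde y$ has its endpoints in $I$ or in $J$. Hence no lift of $c$ cuts $\zeta$. The last sentence of the statement follows from Lemma \ref{lem;count}.
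\end{proof}

\begin{lemma}[Small intersection]\label{lem;inter}
Let $v$ be a curve and $x$ a curve or an arc, both crossing $c$. If $i(v,x)\leq i(c,x)$, then every $c$-strand of $v$ is within $3$ of some $c$-strand of $x$. In particular $\delta_c(v,x)\leq4$.
\end{lemma}

\begin{proof}
Let $\eta=(I,J)$ be defined by a lift $\tilde v$. Let $l,m,r$ count the lifts of $x$ cutting $\eta$. Each of the $i(c,x)$ points $q\in c\cap x$ defines a strand $\xi_q=(I_q,J_q)$. It suffices to prove
\begin{equation}\label{eq;sum}
\sum_q\big(\tau(\eta,\xi_q)+i(I,I_q)+i(J,J_q)\big)\leq 2\,i(v,x),
\end{equation}
for then $\kappa(\eta,\xi_q)\leq3$ for some $q$. The proof of Lemma \ref{lem;count} gives
$$\sum_q\tau(\eta,\xi_q)\leq m,\qquad\sum_a i(I,a)\leq l,\qquad\sum_a i(J,a)\leq r,$$
where $a$ runs over the components of $x\setminus c$. Each $a$ occurs at most twice in the list of all the $I_q$ and $J_q$.

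The lines cutting $\eta$ lie strictly between the two lifts of $c$ that precede and follow $\tilde c$ along $\tilde v$. If $i(v,c)\geq2$, they are therefore pairwise inequivalent under the stabilizer of $\tilde v$. So $l+m+r\leq i(v,x)$, and the sum in (\ref{eq;sum}) is at most $m+2l+2r\leq 2\,i(v,x)$.

If $i(v,c)=1$, the lines counted by $l$ and $m$ are still pairwise inequivalent, so $l+m\leq i(v,x)$. In this case $I$ and $J$ have the same underlying arc, and the sum is at most $m+2l\leq 2\,i(v,x)$.
\end{proof}

\section{Rotations and windmills}\label{sec;wind}

\subsection{Definitions}

Define a pseudo-metric on $\calA_c$ by
$$\bar d_c(\xi,\eta)=\inf_{h\in G^c}d_c(\xi,h\eta).$$
We have $\bar d_c\leq d_c$, and each $g\in G$ carries $\bar d_c$ to $\bar d_{gc}$.

\begin{defi}[Rotation property]
The surface $\Sigma$ has the \emph{rotation property} if $\bar d_c(\xi,t_c^k\xi)\geq44$ for every system of exponents $n$, every curve $c$ with $n(c)\neq0$, every $c$-strand $\xi$ and every $k\neq0$.
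\end{defi}

\emph{Throughout this section we assume that $\Sigma$ has the rotation property.} It will be proved by induction in Section \ref{sec;loops}. Fix a system of exponents, and a curve $o$, called the \emph{centre}. It may have exponent $0$. For a set $W$ of curves, let $H_W=\langle t_c,\ c\in W\rangle$.

\begin{defi}[Windmills]
A \emph{windmill} is a pair $W\subset P$ of $H_W$-invariant sets of curves, such that $W$ contains all curves disjoint from $o$, and $\pi_c(P)$ has $\bar d_c$-diameter at most $12$ for every $c\notin W$.
\end{defi}

Given a windmill, write $H=H_W$. A \emph{gap} is a curve $c\notin W$ for which $\pi_c(P)$ has $d_c$-diameter at least $7$. Let $Z$ be the union of $P\setminus W$ and of the set of gaps, and let $X=W\cup Z$. Both $Z$ and $X$ are $H$-invariant. Let $Z^*=\{z\in Z: n(z)\neq0\}$.

\begin{lemma}\label{lem;gaps}
If $c\notin X$, then $\pi_c(X)$ has $d_c$-diameter at most $8$. If $z\in Z^*$, $k\neq0$ and $\xi,\eta\in\pi_z(X)$, then
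\begin{equation}\label{eq;30}
\bar d_z(\xi,t_z^k\eta)\geq30 .
\end{equation}
\end{lemma}

\begin{proof}
Let $c\notin W$, and let $z$ be a gap crossing $c$. Since $\pi_z(P)$ has diameter at least $7$, some $y\in P$ satisfies $\delta_z(c,y)\geq4$. By Lemma \ref{lem;behr}, $y$ has a $c$-strand within $1$ of all $c$-strands of $z$. Hence $\pi_c(X)$ lies in the $1$-neighbourhood of $\pi_c(P)$.

If $c\notin X$, then $\pi_c(P)$ has $d_c$-diameter at most $6$, which gives the first claim. If $z\in Z^*$, then $\pi_z(X)$ has $\bar d_z$-diameter at most $14$, and the rotation property gives the second.
\end{proof}

\subsection{Unfolding}

Let $A$ be the right-angled Artin group on the generators $t_z$, $z\in Z^*$, in which two generators commute when the curves are disjoint. It maps to $G$, and $H$ acts on it by permuting the generators.

A \emph{syllable} is a nontrivial power of a generator $t_z$, and $z$ is its \emph{letter}. Let $|w|$ be the least number of syllables needed to write $w\in A$. Words realizing $|w|$ are \emph{reduced}. Two reduced words for $w$ differ by exchanges of adjacent commuting syllables. A letter is \emph{first} (or \emph{last}) for $w$ if some reduced word for $w$ begins (or ends) with it.

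Given $z\in Z^*$, take a longest prefix of $w$ whose letters are disjoint from $z$. This gives a reduced expression
\begin{equation}\label{eq;dec}
w=t_z^k\,a\,u,
\end{equation}
where the letters of $a$ are disjoint from $z$ and different from it, and all first letters of $u$ cross $z$. Here $k\neq0$ exactly when $z$ is a first letter of $w$.

\begin{lemma}[Ping-pong]\label{lem;pp}
Let $z\in Z^*$ and $y\in X$, and write $w\in A$ as in (\ref{eq;dec}).
\begin{enumerate}
\item If $k\neq0$ and all last letters of $w$ cross $y$, then $wy$ crosses $z$.
\item If $wy$ crosses $z$, then, for $\bar d_z$, one of its $z$-strands is within $1$ of $t_z^k\pi_z(X)$, and all of them are within $2$.
\end{enumerate}
Consequently, under the hypotheses of the first point,
\begin{equation}\label{eq;29}
\delta_z(x,wy)\geq29\quad\text{for every $x\in X$ crossing $z$,}
\end{equation}
and in particular $wy\notin X$.
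\end{lemma}

\begin{proof}
The consequence follows from the two points and (\ref{eq;30}). We prove the two points by induction on $|w|$, treating for each length the case $k\neq0$ first.

Since $t_z^ka$ fixes $z$ and $a\in G^z$, it suffices to locate $uy$. Write $u=u_1u_2$, reduced, where the letters of $u_2$ are disjoint from $y$ and all last letters of $u_1$ cross $y$. Then $uy=u_1y$.

If $u_1=1$, the second point is clear. Under the hypotheses of the first point we then have $u=1$, so $z$ is a last letter of $w$, and it crosses $y$.

If $u_1\neq1$, let $z'$ be a first letter of $u_1$. It crosses $z$. By induction, (\ref{eq;29}) holds for $u_1$ and $z'$, so $\delta_{z'}(z,u_1y)\geq29$. By Lemma \ref{lem;behr}, $u_1y$ crosses $z$, and has a $z$-strand within $1$ of $\pi_z(z')\subset\pi_z(X)$. Both points follow.
\end{proof}

Every letter crosses $o$. Thus $wo\notin X$ for $w\neq1$, whereas $Ho\subset X$. It follows that $A$ embeds in $G$, and that $\langle A,H\rangle=A\rtimes H$.

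\begin{prop}[Unfolding]\label{prop;unfold}
The pair $W'=P'=AX$ is a windmill, and $H_{W'}=A\rtimes H$.
\end{prop}

\begin{proof}
Only the bound on diameters needs a proof. Let $c\notin AX$, and let $y,y'\in AX$ cross $c$. Choose $w_0,w\in A$ with $y\in w_0X$, $y'\in w_0wX$ and $|w|$ minimal. After translating by $w_0^{-1}$, we have $y\in X$ and $y'=wx$ with $x\in X$. By minimality, the first letters of $w$ cross $y$, and its last letters cross $x$.

Let $s_1\cdots s_r$ be a reduced word for $w$, with $s_j=t_{z_j}^{k_j}$. Put $w_j=s_1\cdots s_j$ and $c_j=w_{j-1}z_j=w_jz_j$. Say that a curve is \emph{good at $j$} if all its $c$-strands are within $\bar d_c$-distance $2$ of $\pi_c(w_jX)$. Then $y$ is good at $0$, and $y'$ is good at $r$. By Lemma \ref{lem;gaps}, $\pi_c(w_jX)$ has diameter at most $8$. It is therefore enough to find an index at which both curves are good.

If $c_j$ is disjoint from $c$, then $w_jw_{j-1}^{-1}=t_{c_j}^{k_j}\in G^c$. Being good at $j-1$ is then the same as being good at $j$.

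Suppose that $c_j$ crosses $c$. Apply Lemma \ref{lem;pp} to $s_j\cdots s_r$ and $x$, and to $w_j^{-1}$ and $y$. It shows that the $z_j$-strands of $w_{j-1}^{-1}y'$ are within $2$ of $t_{z_j}^{k_j}\pi_{z_j}(X)$, and that those of $w_{j-1}^{-1}y$ are within $2$ of $\pi_{z_j}(X)$. By (\ref{eq;30}), $\delta_{c_j}(y,y')\geq26$. So one of $\delta_{c_j}(c,y)$ and $\delta_{c_j}(c,y')$ is at least $4$. By Lemma \ref{lem;behr}, the $c$-strands of the corresponding curve are within $2$ of $\pi_c(c_j)$. That curve is good at both $j-1$ and $j$.

Now take the largest $j$ at which $y$ is good. If $j=r$ we are done. Otherwise $c_{j+1}$ crosses $c$ and $y$ is not good at $j+1$, so $y'$ is good at $j$.
\end{proof}

\begin{lemma}[Adding a neighbour]\label{lem;neighbour}
Assume that $Z$ is empty, and let $v\notin W$ minimize $i(v,o)$. Then $(W,\,W\cup Hv)$ is a windmill.
\end{lemma}

\begin{proof}
Here $P=W$, and $\pi_c(W)$ has diameter at most $6$ for all $c\notin W$. If $c\notin W$ crosses $hv$, with $h\in H$, then $i(hv,ho)\leq i(c,ho)$ by the choice of $v$. By Lemma \ref{lem;inter}, $\pi_c(hv)$ lies within $3$ of $\pi_c(ho)\subset\pi_c(W)$.
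\end{proof}

\subsection{Towers of windmills}\label{sec;tower}

Let $W_0=P_0$ be the set of curves disjoint from $o$. This is a windmill, by Lemma \ref{lem;count}. Define $(W_\lambda,P_\lambda)$ by transfinite recursion. At a successor step, unfold if $Z$ is non-empty, and add a neighbour otherwise. At a limit step, take unions, which preserves the definition.

Each successor step enlarges $W$ or $P$, so the process ends, and $W$ is then the set of all curves. We obtain a continuous increasing chain of subgroups $H_\lambda$, with union $G$, such that
$$H_0=\langle t_o\rangle\,G^o,\qquad H_{\lambda+1}=A_\lambda\rtimes H_\lambda .$$
The group $A_\lambda$ is trivial when a neighbour is added.

\begin{prop}\label{prop;green}
\begin{enumerate}
\item (Stabilizer) The stabilizer of $o$ in $G$ is $\langle t_o\rangle G^o$.
\item (Greendlinger property) There is a function $\hgt$, from the orbit $Go$ to a well-ordered set, with the following property. For each $v\in Go\setminus\{o\}$, there are a curve $e$ of nonzero exponent crossing $o$ and $v$, and an integer $k$, such that $\delta_e(o,v)\geq29$ and $\hgt(t_e^{-k}v)<\hgt(v)$.
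\end{enumerate}
In particular, a curve and its image by an element of $G$ are either equal or crossing.
\end{prop}

\begin{proof}
Let $g\notin H_0$. For some $\lambda$ we have $g=wh$, with $1\neq w\in A_\lambda$ and $h\in H_\lambda$. Then $w^{-1}o\notin X_\lambda$ and $ho\in X_\lambda$, so $go\neq o$.

For $v\neq o$ in $Go$, let $\lambda$ be least such that $v\in H_{\lambda+1}o$. Write $v=wy$, with $y\in H_\lambda o$, $w\in A_\lambda$ and $|w|$ minimal. Put $\hgt(v)=(\lambda,|w|)$, ordered lexicographically, and give $o$ the least height. The last letters of $w$ cross $y$. By (\ref{eq;29}), any first syllable $t_e^k$ of $w$ is as required.

The last assertion follows from Lemma \ref{lem;count}, since the centre is arbitrary.
\end{proof}

\section{Short loops, and the rotation property}\label{sec;loops}

\subsection{Balanced loops}

\begin{defi}[Short loops]
A \emph{short loop} with \emph{holonomy} $g\in G$ and period $\ell\geq1$ is a sequence $(\alpha_j)_{j\in\bbZ}$ of framed arcs at a puncture, such that
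$$\alpha_{j+\ell}=g\alpha_j,\qquad i(\alpha_j,\alpha_{j+1})\leq2,\qquad\sum_{j=0}^{\ell-1}\big(1+i(\alpha_j,\alpha_{j+1})\big)\leq43 .$$
The last sum is its \emph{length}, and the $\alpha_j$ are its \emph{vertices}. The loop is \emph{balanced} if
$$\sum_{j=0}^{\ell-1}\lfloor\alpha_j,\alpha_{j+1}\rfloor\ \leq\ 0\ \leq\ \sum_{j=0}^{\ell-1}\lceil\alpha_j,\alpha_{j+1}\rceil .$$
\end{defi}

These sums can be computed over any period. A loop is determined by its holonomy and one period.

\begin{prop}\label{prop;rot}
Every surface has the rotation property, and all its short loops are balanced, for every system of exponents.
\end{prop}

We argue by induction on the complexity. A thrice-punctured sphere has no curves. Its group $G$ is trivial, so $\alpha_\ell=\alpha_0$, and loops are balanced. For the rest of this section, $\Sigma$ contains a curve, and the proposition holds for all surfaces of smaller complexity.

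\begin{lemma}\label{lem;rot}
The surface $\Sigma$ has the rotation property.
\end{lemma}

\begin{proof}
Otherwise, there is a path $\xi_0,\dots,\xi_\ell=t_c^kh\xi_0$ of length at most $43$ in $\calA_c$, with $h\in G^c$ and $kn(c)\neq0$. We may assume $\ell\geq1$, using a constant step if necessary. Choose representatives $\xi_j=(I_j,J_j)$ with
$$(I_\ell,J_\ell)=(h^-I_0,\ \gamma^\nu h^+J_0),\qquad|\nu|\geq44 .$$
The sequences $I_0,\dots,I_\ell$ and $J_0,\dots,J_{\ell-1},\gamma^{-\nu}J_\ell$ are periods of short loops in $\Sigma^-$ and $\Sigma^+$. These loops are balanced, so
$$\nu\leq\sum_j\big(\lceil J_j,J_{j+1}\rceil-\lfloor I_j,I_{j+1}\rfloor\big).$$
Every integer strictly between $\lfloor I_j,I_{j+1}\rfloor$ and $\lceil J_j,J_{j+1}\rceil$ is counted by $\tau(\xi_j,\xi_{j+1})$. So the $j$-th term is at most $\kappa(\xi_j,\xi_{j+1})$, and $\nu\leq43$. Symmetrically $-\nu\leq43$, a contradiction.
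\end{proof}

The results of Section \ref{sec;wind} now apply to $\Sigma$, for every centre and every system of exponents.

\begin{lemma}[Reducible holonomy]\label{lem;red}
A short loop whose holonomy fixes a curve is balanced.
\end{lemma}

\begin{proof}
Suppose that the holonomy fixes $b$. By Proposition \ref{prop;green}, it equals $t_b^kh$ with $h\in G^b$. Let $\Sigma'$ be the component of $\Sigma\setminus b$ containing the puncture $p$ of the loop. Let $\Omega\subset\bbH^2$ be the lift of $\Sigma'$ containing a horoball at $\tilde p$. Intersecting a framed arc $\alpha$ with $\Omega$ gives a framed arc $\bar\alpha$ of $\Sigma'$.

This map is weakly increasing and commutes with $\gamma$. It does not increase intersection numbers, since segments in $\Omega$ with alternating ends belong to crossing lines. It is equivariant for the twists about curves of $\Sigma'$. It is unchanged by $t_b$, and by the twists about curves in the other component.

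Thus $(\bar\alpha_j)$ is a short loop of $\Sigma'$, and it is balanced. Since $\lfloor\alpha,\beta\rfloor\leq\lfloor\bar\alpha,\bar\beta\rfloor$ and $\lceil\alpha,\beta\rceil\geq\lceil\bar\alpha,\bar\beta\rceil$, so is $(\alpha_j)$.
\end{proof}

\subsection{Two corners are too many}

\begin{lemma}\label{lem;corners}
Let $g\in G$, and let $(c_i)_{i\in\bbZ}$ be curves such that, for all $i$, $c_{i+2}=gc_i$, $c_i$ crosses $c_{i+1}$, and $\delta_{c_i}(c_{i-1},c_{i+1})\geq29$. Then every short loop with holonomy $g$ has a vertex disjoint from $c_0$ or from $c_1$.
\end{lemma}

\begin{proof}
Suppose not. By periodicity, all vertices cross all the $c_i$. For a vertex $\alpha$, let
$$E(\alpha)=\{i:\ \delta_{c_i}(\alpha,c_{i+1})\geq4\}.$$

If $i\in E(\alpha)$, Lemma \ref{lem;behr} gives $\delta_{c_{i+1}}(\alpha,c_i)\leq2$, hence $\delta_{c_{i+1}}(\alpha,c_{i+2})\geq27$. Therefore $i+1\in E(\alpha)$, and $i(c_{i+1},\alpha)<i(c_{i+2},\alpha)$ by Lemma \ref{lem;inter}. If $i\notin E(\alpha)$, then $\delta_{c_i}(\alpha,c_{i-1})\geq26$, and $i(c_i,\alpha)<i(c_{i-1},\alpha)$ by the same lemma.

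Intersection numbers cannot decrease forever, so $E(\alpha)$ is neither $\bbZ$ nor empty. It thus consists of the integers at least equal to some $\varphi(\alpha)$. We have $\varphi(g\alpha)=\varphi(\alpha)+2$, so we can define
$$j_i=\max\{j:\varphi(\alpha_j)\leq i\}.$$
Then $j_{i-1}\leq j_i$ and $j_{i+2}=j_i+\ell$. Let $L_i$ be the length of the loop between the indices $j_{i-1}$ and $j_i$.

By Lemma \ref{lem;behr}, the vertex of index $j_{i-1}$ has a $c_i$-strand within $1$ of all $c_i$-strands of $c_{i-1}$. The vertex of index $j_i+1$ has all its $c_i$-strands within $3$ of all those of $c_{i+1}$. By Lemma \ref{lem;count}, the part of the loop between these two vertices projects to a path of length at most $L_i+3$ in $\calA_{c_i}$. Hence
$$29\leq1+(L_i+3)+3,$$
that is, $L_i\geq22$. The loop has length $L_0+L_1\geq44$, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop;rot}}

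Let $\calB\subset G$ be the set of holonomies of unbalanced short loops, and suppose that it is non-empty. It is invariant under conjugation. By Lemma \ref{lem;red}, none of its elements fixes a curve.

It also has the following \emph{bending} property. If an unbalanced short loop with holonomy $g$ has a vertex $\alpha_j$ disjoint from a curve $e$, then $t_e^kg\in\calB$ for all $k$. Indeed $\alpha_{j+\ell}=gt_e^k\alpha_j$, so $\alpha_j,\dots,\alpha_{j+\ell}$ is also a period of an unbalanced short loop with holonomy $gt_e^k$. This element is conjugate to $t_e^kg$.

\medskip\noindent\emph{A minimal holonomy.}
Take a tower of windmills with any centre. The set $\calB$ does not meet $H_0$. So the first group of the tower that meets $\calB$ is an unfolding $A\rtimes H$, of a windmill whose associated sets we denote by $W$, $Z$, $X$. Let $r\geq1$ be the least value of $|w|$ over the elements $wh\in\calB$, with $w\in A$ and $h\in H$. Fix a first letter $b$ of some $w$ realizing it.

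The function equal to $n$ on $W$, and to $0$ elsewhere, is a system of exponents. Apply Proposition \ref{prop;green} to this system, with centre $b$. It gives a function $\hgt$ on the orbit $Hb$. Among the elements $g=wh\in\calB$ such that $|w|=r$ and $b$ is a first letter of $w$, choose one that minimizes $\hgt(hb)$.

Write $w=t_b^kau$ as in (\ref{eq;dec}), and put $f=t_b^ka$ and $y=hb\in X$. Then $fb=b$ and $gb=fuy$.

\medskip\noindent\emph{The second corner.}
Write $u=u_1u_2$, reduced, where the letters of $u_2$ are disjoint from $y$ and the last letters of $u_1$ cross $y$. We define a curve $e$ and an integer $k'$ in two cases.
\begin{enumerate}
\item If $u_1\neq1$, let $t_e^{k'}$ be a first syllable of $u_1$. It is a first syllable of $u$, so $e$ crosses $b$.
\item If $u_1=1$, then $uy=y$, and $y\neq b$ because $gb\neq b$. The Greendlinger property gives $e\in W$ crossing $b$ and $y$, and $k'$, with $\delta_e(b,y)\geq29$ and $\hgt(t_e^{-k'}y)<\hgt(y)$.
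\end{enumerate}
In both cases $e\in X$ and $\delta_e(b,uy)\geq29$; in the first case this is (\ref{eq;29}). Put $b'=fe$. Then $b'$ crosses $b$ and $gb$, and
$$\delta_{b'}(b,gb)\geq29 .$$

\medskip\noindent\emph{The first corner.}
The $b$-strands of $b'=t_b^kae$ lie in $t_b^kG^b\pi_b(X)$. The curve
$$g^{-1}b'=(h^{-1}u^{-1}h)(h^{-1}e)$$
crosses $b$, and $h^{-1}e\in X$.

We claim that $b$ is not a first letter of $h^{-1}u^{-1}h\in A$. Otherwise there is a reduced expression $u=u_0t_{hb}^j$ with $j\neq0$. Then $g=t_b^kau_0h\,t_b^j$ is conjugate to $t_b^{j+k}au_0h$, against the minimality of $r$.

By Lemma \ref{lem;pp}, $g^{-1}b'$ therefore has a $b$-strand within $\bar d_b$-distance $1$ of $\pi_b(X)$. By (\ref{eq;30}),
$$\delta_b(g^{-1}b',b')\geq29 .$$

\medskip\noindent\emph{Bending.}
Apply Lemma \ref{lem;corners} to $c_{2i}=g^ib$ and $c_{2i+1}=g^ib'$. An unbalanced short loop with holonomy $g$ has a vertex disjoint from $b$ or from $b'$.

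If it has a vertex disjoint from $b$, then $t_b^{-k}g=auh\in\calB$, against the minimality of $r$. Hence it has a vertex disjoint from $b'$, and
$$t_{b'}^{-k'}g=f\,t_e^{-k'}u\,h\in\calB .$$
In case 1, $|ft_e^{-k'}u|<r$, which is again impossible. In case 2, this element is $(fu')h'$, where $u'=t_e^{-k'}ut_e^{k'}\in A$ and $h'=t_e^{-k'}h\in H$. The word $t_b^kau'$ has $r$ syllables. It is reduced, by the minimality of $r$, so $b$ is a first letter of $fu'$. But $\hgt(h'b)<\hgt(hb)$, which contradicts the choice of $g$.

Thus $\calB$ is empty, and the induction is complete. \qed

\section{Conclusion, and proofs of the theorems}

\subsection{The presentations: Theorem \ref{theo;main}}

For a multicurve $\sigma$, let $G(\Sigma\setminus\sigma,n)$ be the product of the groups associated to the components of $\Sigma\setminus\sigma$. It maps naturally to $G$. Let $\bbZ^\sigma=\langle t_c,\ c\in\sigma\rangle$. Recall that cutting along $\sigma$ defines a homomorphism from its stabilizer in $\MCG(\Sigma)$ to $\MCG(\Sigma\setminus\sigma)$. The kernel is the free abelian group on the $T_c$, $c\in\sigma$ \cite[Prop.~3.20]{FM}.

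We prove injectivity by induction on the complexity; it is trivial if $\Sigma$ has no curves. Let $g\in G$ be trivial in $\MCG(\Sigma)$, and let $o$ be a curve. By Propositions \ref{prop;rot} and \ref{prop;green}, $g=t_o^kh$, where $h$ comes from $G(\Sigma\setminus o,n)$. Cutting along $o$ shows that $h$ is trivial in $\MCG(\Sigma\setminus o)$. By induction $h=1$. Then $T_o^{kn(o)}=1$, so $t_o^k=1$ and $g=1$.

From now on we identify $G$ with its image. In particular, for a windmill, $H_W$ is the group associated to the system $n_W$ equal to $n$ on $W$ and to $0$ elsewhere.

\begin{coro}\label{coro;stab}
An element of $G$ that preserves a multicurve $\sigma$ fixes each of its components, and $\Stab_G(\sigma)=\bbZ^\sigma\times G(\Sigma\setminus\sigma,n)$. The group $G$ is torsion-free.
\end{coro}

\begin{proof}
The components are fixed by the last assertion of Proposition \ref{prop;green}. Applying the first point of that proposition to one component after another, we see that the two factors generate the stabilizer. They commute. The second one injects in $\MCG(\Sigma\setminus\sigma)$, where the first one is trivial, so the product is direct.

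By induction on the complexity, $H_0$ is torsion-free. So are all the $H_\lambda$, since right-angled Artin groups are torsion-free.
\end{proof}

We build the second presentation of Theorem \ref{theo;main} along a tower of windmills. We require at each stage that every nontrivial $t_c$, $c\in W_\lambda$, be conjugate in $H_\lambda$ to a generator. For $H_0=\langle t_o\rangle\times G(\Sigma\setminus o,n)$, use induction on the complexity. At limit stages, take unions.

A presentation of $A\rtimes H$ is obtained from one of $H$ by adding a generator $t_z$ for each $H$-orbit in $Z^*$, and two families of relations. The first says that $t_z$ commutes with $ht_{z'}h^{-1}$, for $h\in H$, whenever $hz'$ is disjoint from $z$. The second says that $t_z$ commutes with generators of $\Stab_H(z)$. By Corollary \ref{coro;stab} for $n_W$, this stabilizer is generated by the $t_e$ with $e\in W$ disjoint from $z$. All the new relators thus have the required form. \qed

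\subsection{Small exponents: Theorem \ref{theo;small}}

Take a one-holed torus in $\Sigma$, with boundary $c$. Its mapping class group is the braid group $B_3$. The standard generators $\sigma_1,\sigma_2$ are twists about non-separating curves, and $T_c=(\sigma_1\sigma_2)^6$. For $N\leq5$, the quotient of $B_3$ by the normal closure of $\sigma_1^N$ is finite \cite{Cox}.

Hence, for some $m>0$, the element $T_c^{mN}$ is a product of conjugates of $\sigma_1^{\pm N}$. The abelianization of $B_3$ shows that the signs in this product add up to $12m$. This is a relation among $N$-th powers of twists in $\Sigma$. Its left side is trivial if $c$ is peripheral, and $c$ is separating otherwise.

The group defined by the conjugation relations has a homomorphism to $\bbZ$ sending $t_a$ to $1$ if $a$ is non-separating, and to $0$ otherwise. It takes the values $0$ and $12m$ on the two sides of our relation. So this relation does not follow from the conjugation relations. \qed

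\subsection{Homology and asphericity: Theorem \ref{theo;homology}}

\begin{proof}[Proof of the first point]
Call a multicurve, possibly empty, \emph{active} if all its components have nonzero exponent. Its \emph{torus class} is the fundamental class of $\bbZ^\sigma$. We argue by induction on the complexity. We show along a tower that the torus classes of the $H_\lambda$-orbits of active multicurves in $W_\lambda$ form a basis of $H_*(H_\lambda)$. For $H_0$, this follows from the K\"unneth formula. The property passes to increasing unions.

Consider an unfolding $A\rtimes H$. The group $H$ acts on the Salvetti complex of $A$, which is a $K(A,1)$. Its cells correspond to the multicurves $\sigma\subset Z^*$, and their closures are tori. The stabilizer of a cell fixes it pointwise, by Corollary \ref{coro;stab}. Filter the Borel construction by the skeleta of this complex. Every relative class lifts to a product with one of these tori, so
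$$H_k(A\rtimes H)=\bigoplus_{\sigma}\ H_{k-|\sigma|}(\Stab_H(\sigma)),$$
where $\sigma$ runs over representatives of $H$-orbits. For $\sigma\neq\emptyset$, we have $\Stab_H(\sigma)=G(\Sigma\setminus\sigma,n_W)$, whose homology is known by induction. We obtain a basis consisting of the torus classes of the $H$-orbits of active multicurves in $X$.

It remains to identify these orbits with the $(A\rtimes H)$-orbits of active multicurves in $AX$. Suppose that $y$ and $wy$ both lie in $X$, with $w\in A$. Remove the last syllables of $w$ that fix $y$, as long as possible. By Lemma \ref{lem;pp} nothing remains, so $wy=y$. This proves injectivity.

For surjectivity, write each component of a multicurve $\mu\subset AX$ as $wx$, with $x\in X$ and $|w|$ minimal. Suppose that one of these elements $w$ has a first syllable $t_z^k$. The corresponding component crosses $z$, by Lemma \ref{lem;pp}. All $z$-strands of $\mu$ are within $1$ of each other. By that lemma and (\ref{eq;30}), the element associated to any component crossing $z$ also begins with $t_z^k$. The other components are fixed by $t_z$. Thus $t_z^{-k}$ decreases the sum of the lengths $|w|$, and after finitely many such steps $\mu$ lies in $X$.
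\end{proof}

\begin{proof}[Proof of the second point]
Let $\overline{\mathcal T}$ be the augmented Teichm\"uller space of $\Sigma$. We recall its standard structure (see \cite{HK}). It has one stratum for each multicurve $\sigma$, whose closure is the augmented Teichm\"uller space of $\Sigma\setminus\sigma$. The stabilizer of a point of this stratum has finite image in $\MCG(\Sigma\setminus\sigma)$. The point has a neighbourhood, invariant under its stabilizer and disjoint from its other translates, whose quotient by $\langle T_c,\ c\in\sigma\rangle$ is a polydisc. In this polydisc, the boundary consists of one coordinate hyperplane for each $c\in\sigma$, with monodromy $T_c$.

By Corollary \ref{coro;stab}, the stabilizer of such a point in $\Gamma_N$ is exactly $\bbZ^\sigma$. So $Y=\overline{\mathcal T}/\Gamma_N$ is a complex manifold, with charts obtained by extracting $N$-th roots of these coordinates. The quotient of the pure mapping class group by $\Gamma_N$ acts on it properly, with quotient stack $\overline{\mathcal M}_{g,p}[N]$.

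The open stratum $Y^\circ$ is a $K(\Gamma_N,1)$. The meridians of its complement are the $T_c^N$, so $Y$ is simply connected. By Proposition \ref{prop;green}, two distinct curves in the same orbit cross. Hence $Y\setminus Y^\circ$ is a divisor with simple normal crossings. The components $Y_\sigma$ of its $q$-fold intersections correspond to the orbits of multicurves with $q$ components. By Corollary \ref{coro;stab}, $Y_\sigma$ is the product of the analogous manifolds for the components of $\Sigma\setminus\sigma$. By induction on the complexity, it is contractible if $\sigma\neq\emptyset$.

The Leray spectral sequence of the inclusion $Y^\circ\subset Y$ reads
$$E_2^{s,q}=\prod_{|\sigma|=q}H^s(Y_\sigma;\bbZ)\ \Longrightarrow\ H^{s+q}(\Gamma_N;\bbZ),$$
with $Y_\emptyset=Y$. It is concentrated in the column $s=0$ and the row $q=0$. The edge map $H^q(\Gamma_N;\bbZ)\to E_2^{0,q}$ is evaluation on the torus classes, and it is an isomorphism by the first point. Its surjectivity forces all differentials to vanish. Its injectivity then gives $H^s(Y;\bbZ)=0$ for all $s>0$. Thus $Y$ is simply connected and acyclic, hence contractible. The statement on rational cohomology follows, since the action on $Y$ has finite stabilizers.
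\end{proof}

\end{document}
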